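\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\tr}{\tilde r}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\cl}{\check\lambda}
\newcommand{\TV}{\mathrm{Tot.Var.}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Convergence to viscous Riemann patterns]{Convergence of small BV solutions to viscous Riemann patterns for strictly hyperbolic systems in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior, in the uniform norm, of all solutions of $u_t+A(u)u_x=u_{xx}$ with small total variation. If each characteristic field is linearly degenerate or of finite type, the solution approaches the superposition of rarefactions, shifted viscous shocks and self-similar contact layers associated with its end states. Any combination of waves is allowed, including sonic and composite shocks, and the data need not approach their limits at any rate. For an arbitrary strictly hyperbolic system we prove that the phase portrait $(u,u_x)$ and the total variation converge.

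The proof cuts each wave at prescribed levels and follows the pieces separately, in the spirit of the subdiscontinuity curves of Bianchini and Yu. A balance law for a single piece shows that waves of opposite sign cannot coexist forever.
\end{abstract}

\maketitle

\section{Introduction}

We study the limit $t\to\infty$ for the viscous $N\times N$ system
\begin{equation}\label{sys}
\begin{cases}
u_t+A(u)u_x=u_{xx}, & u:\R^+\times\R\to\R^N,\\
u(0,\cdot)=\bar u\in \mathrm{BV}, & \bar u(\pm\infty)=u^\pm .
\end{cases}
\end{equation}
The matrix $A$ is smooth near a compact set $K$ containing $u^-$. It has real eigenvalues $\lambda_1(u)<\dots<\lambda_N(u)$ and unit right eigenvectors $r_i(u)$. Conservation laws correspond to $A=Df$, but this structure will not be used.

The $i$-th field is \emph{linearly degenerate} if $r_i\cdot\nabla\lambda_i\equiv0$. We call it \emph{of finite type} if at each state
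\[
(r_i\cdot\nabla)^k\lambda_i\neq0\qquad\text{for some }k\ge1 .
\]
Genuinely nonlinear fields have this property with $k=1$, and the piecewise genuinely nonlinear fields of \cite{Liu81,BY} with $k\le2$.

The inviscid Riemann problem with data $u^-,u^+$ is solved in \cite{BB}; see Section \ref{s:rp}. The solution consists of states $u^-=u_0,u_1,\dots,u_N=u^+$ and, for each $i$, of three continuous functions on an interval $[0,s_i]$:
\begin{itemize}
\item a $C^1$ curve $U_i$ from $u_{i-1}$ to $u_i$, parametrized by arc length;
\item a nondecreasing function $\Sigma_i$, the speed of the state $U_i(p)$;
\item a $C^1$ function $V_i\ge0$ vanishing at both endpoints, the slope of the viscous profile at that state.
\end{itemize}
A \emph{simple shock} is a connected component $\alpha=\,]a,b[$ of $\{V_i>0\}$. There are at most countably many. On each of them $\Sigma_i$ equals a constant $\sigma_\alpha$. If $P_\alpha'=V_i(P_\alpha)$ and $P_\alpha(0)=(a+b)/2$, then $U_i(P_\alpha(x-\sigma_\alpha t))$ is a traveling wave of \eqref{sys}. We write
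\[
W_\alpha(\xi):=U_i(P_\alpha(\xi))-U_i(a),\qquad
R_i(\xi):=\int_{\{V_i=0,\ \Sigma_i<\xi\}}U_i'(p)\,dp
\]
for the shock profiles and for the rarefaction part of the $i$-wave.

It has long been expected that the solution of \eqref{sys} approaches a superposition of such waves; the question goes back to Gelfand \cite{Ge}. For a scalar equation it is answered in \cite{IO} when the flux is convex. Nonconvex fluxes are treated in \cite{We,He,HWZ}. Most of these arguments rest on the comparison principle.

For systems, each kind of wave has been handled by its own method. Weak shocks are studied in \cite{Go,Liu85,SX}, shocks of nonconvex modes in \cite{Fr}, rarefactions in \cite{SZ}, contact waves in \cite{LX,HMX}, and shocks combined with contact waves in \cite{Ze}. Patterns containing both shocks and rarefactions remained open for a long time; see \cite{Mat}. In \cite{KVW1,KVW2}, Kang, Vasseur and Wang settle this case for the compressible Navier--Stokes equations by relative entropy with shifts. In \cite{Me} their method is applied to two waves of the extreme families of a general system. We know of no result for an arbitrary pattern of an $N\times N$ system, even when every field is genuinely nonlinear or linearly degenerate.

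In \cite{BB}, Bianchini and Bressan prove that solutions with small total variation exist globally, and that $u(\kappa t,\kappa x)$ tends to the Riemann solution in $L^1_{loc}$ as $\kappa\to\infty$. This covers all strictly hyperbolic systems, but it gives no information on structures of width $o(t)$. Viscous patterns near singular points of a vanishing viscosity limit are the subject of \cite{BCS}.

Without genuine nonlinearity, one inviscid jump need not correspond to one viscous profile. Take the scalar flux $f(u)=u^2(u^2-\delta^2)^2$ and $u^\pm=\pm\delta$. The Riemann solution is a single stationary jump, yet no traveling wave joins $-\delta$ to $\delta$. The jump is made of the simple shocks from $-\delta$ to $0$ and from $0$ to $\delta$, and each of them needs its own shift.

Our main result is the following.

\begin{theorem}\label{t:main}
Suppose that each characteristic field is linearly degenerate or of finite type. There is $\delta>0$ such that, if $\TV\{\bar u\}<\delta$, the solution of \eqref{sys} satisfies
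\[
\lim_{t\to\infty}\ \sup_{x\in\R}\,|u(t,x)-\mathcal U(t,x)|=0,
\]
where
\begin{align*}
\mathcal U(t,x):=u^-&+\sum_{i\ \mathrm{finite\ type}}R_i\Big(\frac xt\Big)+\sum_\alpha W_\alpha\big(x-X_\alpha(t)\big)\\
&+\sum_{i\ \mathrm{lin.\,deg.},\ s_i>0}\Big[U_i\Big(\Omega_i\Big(\frac{x-X_i(t)}{\sqrt t}\Big)\Big)-u_{i-1}\Big].
\end{align*}
The profiles $\Omega_i:\R\to\,]0,s_i[$ are increasing bijections that depend only on $A$ and $u^\pm$. The shifts have these properties:
\begin{itemize}
\item $\dot X_\alpha(t)\to\sigma_\alpha$ and $X_i(t)/t\to\lambda_i(u_i)$;
\item if the simple shock $\alpha$ precedes $\beta$, then $X_\beta(t)-X_\alpha(t)\to+\infty$, also when $\sigma_\alpha=\sigma_\beta$.
\end{itemize}
\end{theorem}

It is derived from a convergence result that needs only strict hyperbolicity.

\begin{theorem}\label{t:general}
For every strictly hyperbolic $A$ there is $\delta>0$ with the following property. If $\TV\{\bar u\}<\delta$, there are functions $p_i(t,x)\in[0,s_i]$, continuous and nondecreasing in $x$, such that as $t\to\infty$:
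\begin{enumerate}
\item uniformly in $x$,
\[
u-u^--\sum_i\big(U_i(p_i)-u_{i-1}\big)\to0,\qquad u_x-\sum_iV_i(p_i)U_i'(p_i)\to0;
\]
\item $\TV\{u(t,\cdot)\}\to s_1+\dots+s_N$;
\item if $t_n\to\infty$ and $p_i(t_n,x_n)\to p\in\,]0,s_i[$, then $x_n/t_n\to\Sigma_i(p)$.
\end{enumerate}
\end{theorem}

The viscosity matrix here is the identity, so the results of \cite{KVW1,KVW2} on physical viscosity are not contained in ours. Smallness is measured by the total variation, whereas the works above mostly use Sobolev or weighted norms. We obtain no rate of convergence.

The main difficulty is to exclude two waves of the same family and of opposite sign that travel side by side forever, at a distance which is unbounded but $o(t)$. Such a pair is invisible under hyperbolic rescaling and in local limits, and it produces almost no interaction.

We treat it with a construction resembling the one that Bianchini and Yu \cite{BY} introduced for front tracking solutions, building on \cite{BL}. They cut a front at fixed levels of the state and follow the resulting subdiscontinuities one by one. These pieces keep their order, and a piece can lose a fixed amount of strength only through a fixed amount of interaction and cancellation. Here the cuts are made at levels of a wave coordinate, and the levels recede by the amount of interaction that has taken place. The new ingredient is a scalar balance law for each piece (Lemma \ref{l:balance}), which replaces the missing comparison principle.

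The gradient decomposition, its interaction estimates and the kernel used for transversal waves come from \cite{BB}. Weights against transversal waves go back to \cite{Go}. Describing a solution by its phase portrait is a familiar device for scalar parabolic equations; see \cite{Po}.

The paper is organized as follows.

Section \ref{s:rp} recalls the Riemann solver.

Section \ref{s:dec} describes the decomposition into viscous waves and derives some consequences of the interaction estimates.

In Section \ref{s:sub} we construct subwave regions and prove that each family becomes monotone.

Sections \ref{s:general} and \ref{s:main} contain the proofs of Theorems \ref{t:general} and \ref{t:main}.

In Section \ref{s:example} we show that Theorem \ref{t:main} fails without its hypothesis on the fields.

\section{Traveling waves and the Riemann problem}\label{s:rp}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $A$ and $K$, unless stated otherwise. Set $\lambda_i^*:=\lambda_i(u^-)$.

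In \cite[Section 4]{BB} a center manifold argument yields unit vectors $\tr_i(u,v,\sigma)$, defined near $(u^-,0,\lambda_i^*)$ and of class $C^k$ with $k$ as large as we wish. With $\tl_i:=\tr_i\cdot A(u)\tr_i$, they satisfy
\begin{equation}\label{cm}
\tr_i(u,0,\sigma)=r_i(u),\qquad
(A-\tl_i)\tr_i=v\big(\tr_{i,u}\tr_i+(\tl_i-\sigma)\tr_{i,v}\big).
\end{equation}
In particular
\begin{equation}\label{cm2}
|\tr_i-r_i(u)|+|\tl_i-\lambda_i(u)|+|\tr_{i,\sigma}|\lesssim|v| .
\end{equation}
Every solution of $u'=v\tr_i$, $v'=(\tl_i-\sigma)v$ is a traveling profile with speed $\sigma$.

\begin{theorem}[{\cite[Section 14]{BB}}]\label{t:rp}
For $u^0$ close to $u^-$ and small $s\ge0$, the system
\begin{equation}\label{fix}
\begin{cases}
U(p)=u^0+\int_0^p\tr_i(U,V,\Sigma),\qquad f(p):=\int_0^p\tl_i(U,V,\Sigma),\\
V=f-\conv_{[0,s]}f,\qquad \Sigma=(\conv_{[0,s]}f)'
\end{cases}
\end{equation}
has exactly one continuous solution on $[0,s]$ with values in a fixed small neighborhood of $(u^0,0,\lambda_i(u^0))$. Negative strengths are obtained by reversing $r_i$. Each $u^+$ close to $u^-$ is reached from $u^-$ by concatenating such curves for $i=1,\dots,N$, for exactly one small $N$-tuple of signed strengths.
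\end{theorem}

These are the curves $(U_i,V_i,\Sigma_i)$ of the introduction, with the $r_i$ oriented so that $s_i\ge0$.

\section{Description of the viscous wave decomposition}\label{s:dec}

From now on $u$ solves \eqref{sys} and $\TV\{\bar u\}<\delta$.

\subsubsection{Wave components}
We recall the results of \cite[Sections 2 and 5--10]{BB}. Let $\theta$ be a smooth odd cutoff with $|\theta'|\le1$, $\theta(s)=s$ for $|s|\le\delta_1$ and $\theta(s)=0$ for $|s|\ge3\delta_1$. Here $\delta_1$ is fixed and $\delta\ll\delta_1$. After an initial time $t_0$ one has
\begin{equation}\label{dec}
u_x=\sum_iv_i\tr_i,\qquad u_t=\sum_iz_i\tr_i,\qquad z_i:=w_i-\lambda_i^*v_i ,
\end{equation}
where $\tr_i$ and $\tl_i$ are evaluated at $(u,v_i,\sigma_i)$, with $\sigma_i:=\lambda_i^*-\theta(w_i/v_i)$.

The scalars $v_i,w_i$ are $C^{1,1}$ functions of $(u,u_x,u_t)$, and their $L^1$ and $L^\infty$ norms in $x$ are $O(\delta)$. By parabolic regularity, their first derivatives and their second $x$-derivatives are bounded in $L^1\cap L^\infty$, uniformly in $t\ge t_0$. The functions $\tl_i$ are Lipschitz in $(t,x)$, and
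\begin{equation}\label{vw}
v_{i,t}+(\tl_iv_i)_x-v_{i,xx}=\phi_i,\qquad w_{i,t}+(\tl_iw_i)_x-w_{i,xx}=\psi_i .
\end{equation}

\subsubsection{Amount of interaction}
Set $h_i:=w_i-\theta(w_i/v_i)v_i$ and
\[
E:=\sum_i\Big(|\phi_i|+|\psi_i|+|v_iw_{i,x}-w_iv_{i,x}|+|v_{i,x}h_i|\Big)+\sum_{i\ne j}|v_iv_j| .
\]
The estimates of \cite[Sections 7--10]{BB} say that $E$ is integrable on $[t_0,\infty[\,\times\R$, with integral $O(\delta)$. We put
\[
I(t):=\int E(t,x)\,dx,\qquad \eta(T):=\int_T^\infty I(t)\,dt,
\]
so that $\eta(T)\to0$ as $T\to\infty$.

\subsubsection{Further estimates}
Let $e_i:=z_i+\tl_iv_i-v_{i,x}$. Equivalently,
\begin{equation}\label{vx}
v_{i,x}=(\tl_i-\sigma_i)v_i+h_i-e_i .
\end{equation}

\begin{lemma}\label{l:e}
One has $|e_i|+|v_ih_i|\lesssim E$.
\end{lemma}

\begin{proof}
Insert \eqref{dec} into \eqref{sys} and use \eqref{cm} and \eqref{vx}:
\[
\sum_ie_i\tr_i=\sum_iv_i\Big(\tr_{i,u}\sum_{j\ne i}v_j\tr_j+\tr_{i,v}(h_i-e_i)+\tr_{i,\sigma}\sigma_{i,x}\Big).
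\]
By \eqref{cm2}, $|v_i\tr_{i,\sigma}\sigma_{i,x}|\lesssim|v_iw_{i,x}-w_iv_{i,x}|$. Since the $v_i$ are small, $\sum|e_i|\lesssim E+\sum|v_ih_i|$.

Where $h_i\neq0$ we have $|w_i|>\delta_1|v_i|$. Moreover $w_i=v_{i,x}-(\tl_i-\lambda_i^*)v_i+e_i$ and $|\tl_i-\lambda_i^*|\le\delta_1/2$. Hence $|w_i|\le2|v_{i,x}|+2|e_i|$ there, and $|v_ih_i|\lesssim E+|h_i||e_i|$. The last term is absorbed because $h_i=O(\delta)$.
\end{proof}

Fix $c>0$ and $\cl_0<\dots<\cl_N$ such that $\lambda_i^*$ is interior to $J_i:=[\cl_{i-1}+2c,\cl_i-2c]$. For small $\delta$, all values of $\lambda_i$ and $\tl_i$ that occur below are interior to $J_i$. Define
\[
\C_i(t):=[\cl_{i-1}t,\cl_it],\qquad \chi(z):=\min\{1,e^{cz}\}.
\]
Then $\chi''=c\chi'-c\,\delta_{z=0}$. We shall also use Kato's inequality $|v_i|_t+(\tl_i|v_i|)_x-|v_i|_{xx}\le|\phi_i|$.

\begin{lemma}\label{l:sep}
As $t\to\infty$, $v_i(t,\cdot)\to0$ in $L^1\cap L^\infty(\R\setminus\C_i(t))$.
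\end{lemma}

\begin{proof}
Let $Z(t):=\int\chi\big(x-x_0-(\cl_i-c)(t-T)\big)|v_i|\,dx$. Since $\tl_i-\cl_i+c\le-c$ and $\chi''\le c\chi'$, we have $Z'\le I$. Therefore
\[
\limsup_{t\to\infty}\int_{\cl_it}^\infty|v_i|\,dx\le Z(T)+\eta(T).
\]
Let $x_0\to\infty$ and then $T\to\infty$. The left half-line is symmetric. Uniform convergence follows because $v_{i,x}$ is bounded.
\end{proof}

For a fixed family $i$, we measure the $j$-waves approaching the point $x$ by
\[
k_j(t,x):=\int\chi\big(\pm(x-x')\big)|v_j(t,x')|\,dx',
\]
with the plus sign if $j>i$ and the minus sign if $j<i$.

\begin{lemma}\label{l:k}
One has $k_j+|k_{j,x}|\lesssim\delta$ and, for every $\beta\in J_i$,
\begin{equation}\label{k}
k_{j,t}+\beta k_{j,x}+k_{j,xx}\le-2c|k_{j,x}|-2c|v_j|+I(t).
\end{equation}
\end{lemma}

\begin{proof}
The first bound is clear. Let $j>i$, so that $\tl_j-\beta\ge4c$. By Kato's inequality, the left side of \eqref{k} is at most $(2\chi''-4c\chi')*|v_j|+I$. This equals the right side. The case $j<i$ is symmetric.
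\end{proof}

\section{Construction of subwave regions}\label{s:sub}

Fix a family $i$ and drop the index from $v,w,z,h,e,\sigma,\tr,\tl$. The \emph{wave coordinate} is
\[
\omega(t,x)=\omega_i(t,x):=\int_{-\infty}^xv(t,x')\,dx'.
\]
By \eqref{vw},
\begin{equation}\label{om}
\omega_t+\tl\omega_x-\omega_{xx}=\Phi,\qquad\text{that is,}\quad\omega_t=z-e+\Phi,\qquad\text{with }|\Phi|\le I(t).
\end{equation}
The limit $m_i:=\lim_{t\to\infty}\omega(t,+\infty)$ exists and is $O(\delta)$. We orient $r_i$ so that $m_i\ge0$.

\begin{definition}
Given a level $a=O(\delta)$ and times $t_0\le T<T'$, let
\[
y^\pm(t,x):=\pm(\omega(t,x)-a)-\int_T^tI .
\]
An \emph{upper} (\emph{lower}) \emph{subwave region} is a connected component of $\{y^+>0\}$ (of $\{y^->0\}$) in the strip $[T,T']\times\R$.
\end{definition}

Upper and lower regions are disjoint. The next lemma shows that a region cannot be created after time $T$, and that its mass obeys a scalar balance law.

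\begin{lemma}\label{l:balance}
There is a weight $k(t,x)\in[0,1]$, depending only on $u$ and $i$, with the following properties. Let $O$ be a union of upper regions, or a union of lower regions. Let $y$ be the corresponding function $y^\pm$, and set $g:=y^2\one_O$.
\begin{enumerate}
\item The function $t\mapsto\sup_xg(t,x)$ is nonincreasing. In particular, every region meets the line $t=T$.
\item For some $\beta(t,x)\in J_i$, the function $G:=e^kg$ satisfies
\begin{equation}\label{bal}
G_t+\big((\beta+2k_x)G\big)_x-G_{xx}\le-v^2\one_O+CI(t)\,G .
\end{equation}
If the field is linearly degenerate, one can take $\beta=\lambda_i(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $g$ and $g_x$ are Lipschitz in $x$, since $y$ vanishes on the relative boundary of $O$. By \eqref{om},
\begin{equation}\label{g}
g_t+\tl g_x-g_{xx}\le-2v^2\one_O .
\end{equation}
As $g$ is bounded, (1) follows from the maximum principle.

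For (2), consider upper regions. Let $\mathcal R(u,s)$ be the flow of $r_i$, and define
\[
Q(u,y):=\int_0^{y}2s\,\lambda_i\big(\mathcal R(u,s-y)\big)\,ds .
\]
For lower regions one uses $\mathcal R(u,y-s)$ instead. Then $Q\one_O=\beta g$, where $\beta\in J_i$ is an average of values of $\lambda_i$. In the linearly degenerate case $\beta=\lambda_i(u)$.

The flow of $r_i$ preserves $r_i$, so $\partial_yQ+r_i\cdot\nabla_uQ=2y\lambda_i(u)$. Hence in $O$
\[
(\beta g)_x=\lambda_i(u)g_x+\nabla_uQ\cdot\big(u_x-v\,r_i(u)\big).
\]
Here $|\nabla_uQ|\lesssim g$. By \eqref{cm2},
\[
|u_x-vr_i(u)|\lesssim v^2+\sum_{j\ne i}|v_j|,\qquad|(\lambda_i(u)-\tl)g_x|\lesssim y\,v^2 .
\]
Since $y=O(\delta)$, all error terms containing $v^2$ are absorbed by the right side of \eqref{g}. We obtain, with $C_0$ independent of $\delta$,
\[
g_t+(\beta g)_x-g_{xx}\le-v^2\one_O+C_0\,g\sum_{j\ne i}|v_j| .
\]

Take $k:=\frac{C_0}{2c}\sum_{j\ne i}k_j$. For small $\delta$, Lemma \ref{l:k} gives $k\le1$ and
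\[
k_t+\beta k_x+k_{xx}+k_x^2\le-C_0\sum_{j\ne i}|v_j|+CI .
\]
The left side of \eqref{bal} equals
\[
e^k\big[g_t+(\beta g)_x-g_{xx}+g(k_t+\beta k_x+k_{xx}+k_x^2)\big],
\]
and the conclusion follows.
\end{proof}

We now show that a piece enclosed between two regions of the opposite kind must die out. Let
\[
B^\pm(t):=\sup_{x_1<x_2<x_3}\min\big\{\pm(\omega(t,x_2)-\omega(t,x_1)),\ \pm(\omega(t,x_2)-\omega(t,x_3))\big\}.
\]

\begin{lemma}\label{l:bump}
One has $B^\pm(t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We treat $B^+$; the other case is symmetric. Given $\kappa>0$, fix $T$ with $\eta(T)<\kappa$. Fix an interval, of length $\ell$, outside which $\omega(T,\cdot)$ is within $\kappa$ of its limit on the respective side.

Suppose that $B^+(T')>10\kappa$ for some $T'>T$. Take $x_1<x_2<x_3$ realizing this inequality, and set $p:=\omega(T',x_2)$. We can choose $a\in[p-9\kappa,p-2\kappa]$ at distance at least $\kappa$ from both limits $\omega(T,\pm\infty)$. The bounded components of $\{\omega(T,\cdot)>a\}$ then have total length at most $\ell$.

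We have $y^+(T',x_2)\ge\kappa$. Let $O$ be the upper region containing $(T',x_2)$. The points $(T',x_1)$ and $(T',x_3)$ lie in lower regions. By Lemma \ref{l:balance}(1), each of them is joined to the line $t=T$ by an arc inside its region. The arcs can be chosen simple, and touching the boundary of the strip only at their endpoints. Since $O$ meets neither arc, it lies to the right of the first and to the left of the second. Thus $O$ is bounded, and $\int g(T,x)\,dx\le\ell$.

Integrating \eqref{bal} and using Gronwall's lemma, we find
\[
\sup_{T\le t\le T'}\int g\,dx+\iint_Ov^2\,dx\,dt\lesssim\ell .
\]
On the other hand, Lemma \ref{l:balance}(1) gives for every $t\in[T,T']$
\[
\kappa^4\le\sup_xg^2\le\Big(\int|g_x|\,dx\Big)^2\le4\int g\,dx\int v^2\one_O\,dx .
\]
Hence $\kappa^4(T'-T)\lesssim\ell^2$. As $\ell$ does not depend on $T'$, we conclude that $B^+(T')\le10\kappa$ for all large $T'$.
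\end{proof}

\begin{lemma}\label{l:mono}
The negative part $v^-$ of $v$ tends to zero in $L^1\cap L^\infty(\R)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $x<x'$ and $d:=\omega(t,x)-\omega(t,x')>0$. The numbers $\omega(t,x)-\omega(t,-\infty)$ and $\omega(t,+\infty)-\omega(t,x')$ add up to $d+m_i+o(1)$. So one of them is at least $d/2-o(1)$, and $d\le2\max B^\pm(t)+o(1)$. By Lemma \ref{l:bump},
\[
D(t):=\sup_{x<x'}\big(\omega(t,x)-\omega(t,x')\big)\to0 .
\]

Given $\varepsilon>0$, choose $T$ with $\eta(T)<\varepsilon$. Choose a compactly supported step function within $\varepsilon$ of $v(T)$ in $L^1$, and let $n$ be its number of sign changes. Let $\hat v$ solve $\hat v_t+(\tl\hat v)_x=\hat v_{xx}$ with this datum at time $T$. Then $\|v(t)-\hat v(t)\|_{L^1}\le2\varepsilon$ for all $t\ge T$.

By Sturm's theorem, the number of sign changes of a solution of a linear parabolic equation does not increase in time \cite{Ma,An}. So $\R$ splits into at most $n+1$ intervals $J$ on which $\hat v(t)$ has one sign. If $\hat v\ge0$ on $J$, then $\int_Jv^-\le\int_J|v-\hat v|$. If $\hat v\le0$ on $J$, then
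\[
\int_Jv^-=\int_Jv^+-\int_Jv\le\int_J|v-\hat v|+D(t).
\]
Thus $\int v^-\le2\varepsilon+(n+1)D(t)$, which proves convergence in $L^1$. Uniform convergence follows because $v_x$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{t:general}}\label{s:general}

Functions on $[0,m_i]$ are extended by their endpoint values. Set $\bar u_0:=u^-$. By Lemma \ref{l:sep}, $u(t,\cl_0t)\to\bar u_0$.

Assume inductively that $u(t,\cl_{i-1}t)$ has a limit $\bar u_{i-1}$. We claim that the solution $(U,V,\Sigma)$ of \eqref{fix} with $u^0=\bar u_{i-1}$ and $s=m_i$ satisfies
\begin{equation}\label{claim}
\lim_{t\to\infty}\ \sup_{x\in\C_i(t)}\big(|u-U(\omega)|+|v-V(\omega)|+|u_x-V(\omega)U'(\omega)|\big)=0 .
\end{equation}
This gives $u(t,\cl_it)\to\bar u_i:=U(m_i)$ and continues the induction. If $m_i=0$, the claim follows from Lemmas \ref{l:sep} and \ref{l:mono}. So let $m:=m_i>0$.

It is enough to show that every sequence $t_n\to\infty$ has a subsequence along which \eqref{claim} holds. The functions $u,u_x,v,\omega$ are uniformly continuous in time, and $I$ is integrable. After moving $t_n$ by $o(1)$ we may therefore assume that $I(t_n)\to0$. In Steps 1--3 all functions are evaluated at $t=t_n$.

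\medskip
{\bf Step 1.} We extract a limit curve. By \eqref{vx} and Lemma \ref{l:e}, $|(v^2)_x|\lesssim|v|+E$. Lemmas \ref{l:sep} and \ref{l:mono} then give, for $x<x'$ in $\C_i(t_n)$,
\[
|u(x')-u(x)|+|v(x')^2-v(x)^2|\lesssim\int_x^{x'}|v|+o(1)=\omega(x')-\omega(x)+o(1).
\]
At the endpoints of $\C_i(t_n)$, the coordinate $\omega$ tends to $0$ and to $m$, and $v$ tends to $0$. By the Arzel\`a--Ascoli argument there are a subsequence and continuous functions $U$ and $V\ge0$ on $[0,m]$ such that
\begin{equation}\label{lim}
u-U(\omega)\to0\ \text{ uniformly in }\C_i(t_n),\qquad v-V(\omega)\to0\ \text{ uniformly in }\R .
\end{equation}
Moreover $U(0)=\bar u_{i-1}$ and $V(0)=V(m)=0$. It remains to identify $U$ and $V$.

\medskip
{\bf Step 2.} Each component $]a,b[$ of $\{V>0\}$ carries a traveling wave. Choose $x_n$ with $\omega(x_n)=(a+b)/2$. Along a further subsequence, the translates by $x_n$ of $u,\omega,v_j,w_j$ converge in $C^1_{loc}$. We denote the limits by hats.

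We have $\hat v(0)>0$. Consider the maximal interval around $0$ on which $\hat v>0$. Since $I(t_n)\to0$, the definition of $E$ and Lemma \ref{l:e} show that on this interval
\[
(\hat w/\hat v)'=0,\qquad\hat h=\hat e=0,\qquad\hat v_j=0\quad(j\ne i).
\]
So the speed is a constant $\hat\sigma$, and by \eqref{dec} and \eqref{vx}
\[
\hat u'=\hat v\,\tr(\hat u,\hat v,\hat\sigma),\qquad\hat v'=\big(\tl(\hat u,\hat v,\hat\sigma)-\hat\sigma\big)\hat v,\qquad\hat\omega'=\hat v .
\]
The second equation prevents $\hat v$ from vanishing, so the interval is $\R$. Being integrable and Lipschitz, $\hat v$ tends to zero at $\pm\infty$. By \eqref{lim}, $(\hat u,\hat v)=(U,V)(\hat\omega)$. Hence $\hat\omega$ maps $\R$ onto $]a,b[$, and
\begin{equation}\label{comp}
V'=\tl(U,V,\hat\sigma)-\hat\sigma\qquad\text{on }]a,b[ .
\end{equation}
A diagonal subsequence works for all components at once. Define $\Sigma:=\hat\sigma$ on each component and, provisionally, $\Sigma:=\lambda_i^*$ on $\{V=0\}$. By \eqref{cm2}, the functions $\tr(U,V,\Sigma)$ and $\tl(U,V,\Sigma)$ are continuous on $[0,m]$. They do not depend on the values of $\Sigma$ on $\{V=0\}$.

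\medskip
{\bf Step 3.} We derive the integral equations. For $\Psi=\tr$ or $\Psi=\tl$,
\begin{equation}\label{Psi}
\Psi(u,v,\sigma)-\Psi(U,V,\Sigma)(\omega)\to0\qquad\text{uniformly in }\C_i(t_n).
\end{equation}
Indeed, where $V(\omega)\le\varepsilon$ the difference is $O(\varep)+o(1)$, by \eqref{cm2} and \eqref{lim}. The set $\{V\ge\varepsilon\}$ is a compact subset of finitely many components. By Lemma \ref{l:mono}, its preimage under $\omega$ stays within a bounded distance of the corresponding points $x_n$. There Step 2 applies.

Multiply \eqref{Psi} by $v=\omega_x$ and integrate. Using Lemma \ref{l:sep}, we get
\[
U(p)=\bar u_{i-1}+\int_0^p\tr(U,V,\Sigma),
\]
and the last term in \eqref{claim} tends to zero. Let $f(p):=\int_0^p\tl(U,V,\Sigma)$ and $F:=f-V$. Since $-z=\tl v-v_x-e$, we also get
\begin{equation}\label{F}
-\int_{-\infty}^xz\,dx'-F(\omega(x))\to0\qquad\text{uniformly in }x .
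\end{equation}

\medskip
{\bf Step 4.} We show that $F$ is convex. Let $H$ be smooth, with $H'$ supported in $]0,m[$. For large $t$ define
\[
M_H(t):=\int\big(H(\omega)-H(0)\one_{x<0}-H(m)\one_{x>0}\big)dx,\qquad N_H(t):=\int H'(\omega)z\,dx .
\]
The function $N_H$ differs from $\int H'(\omega)w\,dx$ by a constant. So \eqref{vw} and \eqref{om} give
\[
N_H'=\int\Big(H''(\omega)(wv_x-vw_x+\Phi w)+H'(\omega)\psi_i\Big)dx=O(I(t)).
\]
Hence $N_H$ has a limit as $t\to\infty$. Integrating by parts at the times $t_n$ and using \eqref{F}, we see that this limit is $\int_0^mH''F\,dp$.

By Lemma \ref{l:sep}, $H'(\omega)$ is supported in $\C_i(t)$ for large $t$. So \eqref{om} gives $M_H'=N_H+O((1+t)I(t))$. Since $I$ is integrable, $t^{-1}\int^t_{t_0} t'I(t')\,dt'\to0$. Therefore
\begin{equation}\label{M}
\lim_{t\to\infty}\frac{M_H(t)}t=\int_0^mH''F\,dp .
\end{equation}
If $H\ge0$ has compact support in $]0,m[$, then $M_H\ge0$. This proves that $F$ is convex.

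We have $F\le f$, with equality on $\{V=0\}$. By \eqref{comp}, $F$ is affine with slope $\hat\sigma$ on each component of $\{V>0\}$. Thus $F=\conv_{[0,m]}f$. As $f\in C^1$, the derivative $F'$ is continuous, and it is within $O(\delta)$ of $\lambda_i^*$. Redefine $\Sigma:=F'$ on $\{V=0\}$. Then $(U,V,\Sigma)$ solves \eqref{fix}, and the uniqueness in Theorem \ref{t:rp} proves \eqref{claim}.

\medskip
{\bf Step 5.} We conclude. Since $u(t,+\infty)=u^+$, Lemma \ref{l:sep} gives $\bar u_N=u^+$. By Theorem \ref{t:rp}, $m_i=s_i$ and the curves just found are $(U_i,V_i,\Sigma_i)$. Set
\[
p_i(t,x):=\min\Big\{s_i,\ \sup_{x'\le x}\omega_i(t,x')\Big\}.
\]
By Lemma \ref{l:mono}, $p_i-\omega_i\to0$ uniformly. Statement (1) follows from \eqref{claim} and Lemma \ref{l:sep}. The same lemmas give $\|u_x\|_{L^1}=\sum_i\|v_i\|_{L^1}+o(1)\to\sum_is_i$, which is (2).

For (3), let $\omega_i(t_n,x_n)\to p\in\,]0,s_i[$. Take $H$ nondecreasing from $0$ to $1$, with $H'$ supported in $]p+\varepsilon,p+2\varepsilon[$. For large $n$ we have $H(\omega_i(t_n,x))=0$ when $x\le x_n$, and so $x_n\le-M_H(t_n)$. By \eqref{M},
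\[
\limsup_{n\to\infty}\frac{x_n}{t_n}\le\int H'\Sigma_i\,dp\le\Sigma_i(p+2\varepsilon).
\]
The lower bound is symmetric, and $\Sigma_i$ is continuous. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

By Theorem \ref{t:general}(1), it suffices to describe $U_i(\omega_i)$ for one family with $s:=s_i>0$. We drop the index again.

\medskip
{\bf Step 1.} We locate the simple shocks. Let $\alpha=\,]a,b[$ be one of them. Since $\omega_x=V(\omega)+o(1)$ uniformly, for large $t$ there is a unique point $Y(t)$ with $\omega(t,Y(t))=(a+b)/2$. As $V$ is Lipschitz, $\omega(t,Y(t)+\cdot)\to P_\alpha$ locally uniformly. By Lemma \ref{l:mono},
\begin{equation}\label{clamp}
\max\{a,\min\{\omega(t,x),b\}\}-P_\alpha(x-Y(t))\to0\qquad\text{uniformly in }x.
\end{equation}
The derivatives of $u$ are bounded, so $u(t,Y(t)+\cdot)\to U\circ P_\alpha$ in $C^2_{loc}$. By \eqref{sys}, $u_t+\sigma_\alpha u_x\to0$ at bounded distance from $Y(t)$.

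Let $l:=U'(P_\alpha(0))$. For large $t$ the equation $l\cdot u(t,X)=l\cdot U(P_\alpha(0))$ has a unique root $X_\alpha(t)$ near $Y(t)$, and $X_\alpha-Y\to0$. The implicit function theorem gives $\dot X_\alpha=-(l\cdot u_t)/(l\cdot u_x)\to\sigma_\alpha$, and \eqref{clamp} holds with $X_\alpha$ in place of $Y$.

Different profiles of one family take values in disjoint open intervals, so their shifts are ordered and separate indefinitely. Shocks of different families have different speeds.

\medskip
{\bf Step 2.} Suppose that the field is of finite type. We claim that, for each $\xi$, the set $Z:=\{V=0,\ \Sigma=\xi\}$ has measure zero.

Otherwise let $Z_0$ be the set of its density points. It is nonempty and has no isolated points. On $Z_0$ we have $U'=r_i(U)$ and $V'=0$, hence $\lambda_i(U)=\xi$. If a smooth function of $U$ is constant on $Z_0$, its derivative along $r_i$ vanishes there. By induction $(r_i\cdot\nabla)^k\lambda_i(U)=0$ on $Z_0$ for all $k\ge1$, a contradiction.

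It follows that the measure of $\{V=0,\ |\Sigma-\xi|\le\varepsilon\}$ tends to zero with $\varepsilon$, uniformly in $\xi$. Now write
\[
U(p_i(t,x))-U(0)=\int_0^sU'(p)\one_{p<p_i(t,x)}\,dp ,
\]
and split the integral into the set $\{V=0\}$ and the simple shocks.

By Theorem \ref{t:general}(3), for large $t$ the conditions $p<p_i(t,x)$ and $\Sigma(p)<x/t$ are equivalent, unless $|\Sigma(p)-x/t|\le\varepsilon$ or $p\notin[\varepsilon,s-\varepsilon]$. So the integral over $\{V=0\}$ is $R_i(x/t)+o(1)$, uniformly in $x$. By \eqref{clamp}, the integral over $\alpha$ is $W_\alpha(x-X_\alpha(t))+o(1)$. The errors can be summed over $\alpha$, because each is at most twice the length of $\alpha$. This settles fields of finite type.

\medskip
From now on the field is linearly degenerate. By uniqueness in Theorem \ref{t:rp}, $U$ is an integral curve of $r_i$, $V\equiv0$, and $\Sigma$ is the constant $\bar\lambda:=\lambda_i(u_i)$. We now continue $U$ beyond $[0,s]$ as an integral curve. Put $\Lambda:=\lambda_i(u)$. By \eqref{claim}, $v\to0$ uniformly, and $\Lambda\to\bar\lambda$ uniformly in $\C_i(t)$.

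\medskip
{\bf Step 3.} The layer has diffusive width: for $0<a<b<s$ and large $t$,
\begin{equation}\label{width}
\big|\{x:\ a\le\omega(t,x)\le b\}\big|\le C_{a,b}\sqrt t ,
\end{equation}
with a constant that may depend on the solution.

Take $\varepsilon>0$ with $3\varepsilon<\min\{a,s-b\}$, and $T$ with $\eta(T)<\varepsilon$. Let $G=e^kg$ correspond to the union of all upper regions of level $a-2\varepsilon$. Let $\tilde G=e^k\tilde g$ correspond to the union of all lower regions of level $b+2\varepsilon$. Both are at least $\varepsilon^2$ on the set in \eqref{width}. Since $G$ vanishes far to the left and $\tilde G$ far to the right, the quantity
\[
\Pi(t):=\iint_{x<x'}G(t,x)\,\tilde G(t,x')\,dx\,dx'
\]
is finite. The two functions satisfy \eqref{bal} with the same drift $\Lambda+2k_x$, so the drift terms cancel in $\Pi'$:
\[
\Pi'\le\int e^{2k}(g_x\tilde g-g\tilde g_x)\,dx+CI\,\Pi\le C+CI\,\Pi .
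\]
Hence $\Pi(t)\lesssim\Pi(T)+t$, which gives \eqref{width}.

\medskip
{\bf Step 4.} We find two approximate conservation laws. By linear degeneracy and \eqref{cm2}, $|\Lambda_x|\lesssim v^2+\sum_{j\ne i}|v_j|$. So \eqref{vw} yields
\begin{align*}
\frac12\frac d{dt}\int v^2+\int v_x^2&=\int\Big((\tl-\Lambda)vv_x-\frac12\Lambda_xv^2+v\phi_i\Big)\\
&\le\frac12\int v_x^2+C\int v^4+CI .
\end{align*}
The Gagliardo--Nirenberg inequality gives $\int v^4\lesssim\|v\|_{L^1}^2\int v_x^2$, and this term is absorbed. Thus
\begin{equation}\label{energy}
\int_{t_0}^\infty\!\!\int v_x^2\,dx\,dt<\infty .
\end{equation}

Define
\[
\gamma_1(p):=\tl_{i,v}(U(p),0,\bar\lambda),\qquad\gamma_2(p):=\nabla\lambda_i(U(p))\cdot\tr_{i,v}(U(p),0,\bar\lambda).
\]
By \eqref{vx} and Lemma \ref{l:e},
\[
v^2|\sigma-\tl|\lesssim|vv_x|+E\le t^{-1/4}v^2+t^{1/4}v_x^2+E .
\]
Taylor expansion at $(U(\omega),0,\bar\lambda)$ therefore gives, in $\C_i(t)$,
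\[
(\tl-\Lambda)v=\gamma_1(\omega)v^2+O(\mathcal E),\qquad\Lambda_x=\gamma_2(\omega)v^2+O(\mathcal E),
\]
where, for some function $\varepsilon(t)\to0$,
\[
\mathcal E:=\varepsilon(t)v^2+t^{1/4}v_x^2+E+I(t)+\sum_{j\ne i}|v_j| .
\]
Combined with \eqref{om}, this shows that for every $\zeta\in C^2$
\begin{equation}\label{zeta}
\zeta(\omega)_t+(\Lambda\zeta(\omega))_x-\zeta(\omega)_{xx}=(-\zeta''-\gamma_1\zeta'+\gamma_2\zeta)(\omega)\,v^2+O(\mathcal E).
\end{equation}

Let $\zeta_1,\zeta_2$ solve $\zeta''+\gamma_1\zeta'=\gamma_2\zeta$, with $(\zeta,\zeta')(0)=(1,0)$ and $(0,1)$ respectively. Since $s$ is small, $\zeta_1$ and $(\zeta_2/\zeta_1)'$ are close to $1$ on a neighborhood of $[0,s]$. Set
\[
\rho:=\zeta_1(\omega),\qquad q:=(\zeta_2/\zeta_1)(\omega).
\]
Let $S_1,S_2=O(\mathcal E)$ be the right sides of \eqref{zeta} for $\zeta_1,\zeta_2$. Let $\mathcal K$ be the increasing function with $\mathcal K(0)=0$ and $\mathcal K'(\zeta_2/\zeta_1)=\zeta_1^2$.

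\medskip
{\bf Step 5.} We rescale. Let $X_i(t)$ be a point where $\omega=s/2$. By Theorem \ref{t:general}(3), $X_i(t)/t\to\bar\lambda$. For large $L$, let $X$ solve
\[
\dot X=(\Lambda-\rho_x/\rho)(t,X),\qquad X(L^2)=X_i(L^2).
\]
Fix $0<\tau_0<1<\tau_1$. On $[\tau_0L^2,\tau_1L^2]$ we have $\dot X=\bar\lambda+o(1)$ and $X=\bar\lambda t+o(L^2)$. So every tube $|x-X(t)|\le CL$ over this time interval lies in $\C_i(t)$ for large $L$.

Use the coordinate $\nu:=\int_{X(t)}^x\rho\,dx'$. Then $\nu_t=\rho_x-\Lambda\rho+d$, with $d:=\int_{X(t)}^xS_1\,dx'$. In the variables $(t,\nu)$, the two laws \eqref{zeta} give
\[
q_t-\mathcal K(q)_{\nu\nu}=(S_2-qS_1)/\rho-d\,q_\nu .
\]
Hence $q^L(\tau,\mu):=q(L^2\tau,L\mu)$ solves $q^L_\tau-\mathcal K(q^L)_{\mu\mu}=\mathcal S^L$, where $\mathcal S^L$ is $L^2$ times the right side above.

Let $\varphi(\mu)$ be a smooth even cutoff, nonincreasing in $|\mu|$. In the rest of this step integrals extend over $\tau_0\le\tau\le\tau_1$, and constants may depend on $\varphi,\tau_0,\tau_1$. Since $\varphi^2|d|\lesssim\int\varphi^2\mathcal E\,dx$ and $\int|q_\nu|\,d\nu\lesssim1$,
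\begin{equation}\label{S}
\iint\varphi^2|\mathcal S^L|\,d\mu\,d\tau\lesssim\frac1L\iint\varphi^2\mathcal E\,dx\,dt\le o(1)+o(1)\iint\varphi^2(q^L_\mu)^2\,d\mu\,d\tau .
\end{equation}
To check the second inequality, we take the terms of $\mathcal E$ in turn.
\begin{itemize}
\item The term $\varepsilon(t)v^2$ produces the last integral.
\item By \eqref{energy}, the terms $t^{1/4}v_x^2$ and $E$ contribute $O(L^{-1/2})$.
\item The term $I(t)$ contributes $O(\eta(\tau_0L^2))$.
\item For $|v_j|$, integrate \eqref{k}, with $\beta=\dot X$, against a cutoff function of $(x-X(t))/L$. The integral of $|v_j|$ over a tube is then bounded by $CL(\sup k_j+\eta(\tau_0L^2))$, the supremum being taken over a larger tube. It tends to zero by Lemma \ref{l:sep}.
\end{itemize}
Multiplying the equation by $\varphi^2q^L$, we obtain $\iint\varphi^2(q^L_\mu)^2\lesssim1+\iint\varphi^2|\mathcal S^L|$. Together with \eqref{S}, this shows that $q^L_\mu$ is bounded in $L^2_{loc}$ and that $\mathcal S^L\to0$ in $L^1_{loc}(]0,\infty[\,\times\R)$.

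\medskip
{\bf Step 6.} We identify the limit. The functions $q^L(\tau,\cdot)$ are bounded in BV. By the equation they are equicontinuous in $\tau$ as distributions, up to an error $o(1)$. So every sequence $L\to\infty$ has a subsequence along which $q^L(\tau,\cdot)\to q^\infty(\tau,\cdot)$ in $L^1_{loc}$ for all $\tau>0$.

The limit is nondecreasing in $\mu$ by Lemma \ref{l:mono}. It is a bounded weak solution of the uniformly parabolic equation
\begin{equation}\label{diff}
q_\tau=\mathcal K(q)_{\mu\mu},
\end{equation}
with $q_\mu\in L^2_{loc}$, and hence a classical one. By \eqref{width}, the limits of $q^\infty(1,\cdot)$ at $\mp\infty$ are $0$ and $q_+:=(\zeta_2/\zeta_1)(s)$.

Mollifying \eqref{diff} at the scale $|\tau-\tau'|^{1/2}$ gives $\|q^\infty(\tau)-q^\infty(\tau')\|_{L^1}\lesssim|\tau-\tau'|^{1/2}$. Thus $q^\infty$ has a monotone trace at $\tau=0$, with the same limits at infinity. By \eqref{width}, the transition of $q^\infty(\tau,\cdot)$ between two interior levels has length $O(\sqrt\tau)$. So the trace is a step function $q_+\one_{\mu>\mu_0}$.

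Bounded solutions of \eqref{diff} are determined by their initial trace, as one sees from Kato's inequality with the weight $1/\cosh\mu$. By scale invariance,
\[
q^\infty=\Theta\Big(\frac{\mu-\mu_0}{\sqrt\tau}\Big),\qquad\mathcal K(\Theta)''+\frac\mu2\Theta'=0,\quad\Theta(-\infty)=0,\quad\Theta(+\infty)=q_+ ,
\]
and $\Theta$ does not depend on the subsequence. The ordinary differential equation shows that $\Theta'>0$. The condition $\omega(L^2,X_i(L^2))=s/2$ therefore fixes $\mu_0$. Define $\Omega_i$ by
\[
(\zeta_2/\zeta_1)(\Omega_i(\xi))=\Theta(\mu-\mu_0),\qquad\frac{d\mu}{d\xi}=\zeta_1(\Omega_i(\xi)),\qquad\mu|_{\xi=0}=0 .
\]
Then $\omega(L^2,X_i(L^2)+L\xi)\to\Omega_i(\xi)$ as $L\to\infty$. The convergence is uniform in $\xi\in\R$, because $\omega$ is monotone up to $o(1)$ and $\Omega_i$ is continuous with the same limits at infinity. Taking $L=\sqrt t$ completes the proof. \qed

\section{A remark on degenerate characteristic fields}\label{s:example}

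If a field is neither linearly degenerate nor of finite type, Theorem \ref{t:general} still applies. However, the end states need not determine the shape of a contact layer. As in \cite[Section 6]{BY}, we let a transversal wave control the convexity of the flux. Consider
\[
a_t-a_x=a_{xx},\qquad b_t+\Big(\frac a2(b^2-d^2)\Big)_x=b_{xx},\qquad d_t+d_x=d_{xx}.
\]
Near the origin the eigenvalues $-1$, $ab$, $1$ are distinct, and $r_2\cdot\nabla\lambda_2=a$. Take $d\equiv\varepsilon$ and $b(0,x)=-\varepsilon\,\mathrm{sign}\,x$, with $\varepsilon>0$ arbitrarily small.

If $a\equiv0$, then $b=-\varepsilon\,\mathrm{erf}(x/2\sqrt t)$.

Now let $a(0,x)=\varepsilon(1+x^2)^{-1/8}$, which leaves the end states unchanged. Then $a>0$ and $|b|\le\varepsilon$. Also $a(t,x)\gtrsim\varepsilon t^{-1/4}$ for $|x|\le t/2$ and $t\ge1$. A primitive $B$ of $b$ solves
\[
B_t+\frac a2(B_x^2-\varepsilon^2)=B_{xx},\qquad B(0,x)=-\varepsilon|x| .
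\]
Since $\pm\varepsilon x$ are solutions, $B\le-\varepsilon|x|$. Integrating the equation, we find
\[
0\le\int\big(-\varepsilon|x|-B(t,x)\big)dx=2\varepsilon t-\frac12\int_0^t\!\!\int a\,(\varepsilon^2-b^2)\,dx\,dt' .
\]
Suppose that $b$ approached the first solution uniformly, up to a shift $o(t)$. Then the inner integral on the right would be at least of order $t^{1/4}$ for all large times, contradicting this inequality. So two solutions with the same end states have different asymptotic layers, and Theorem \ref{t:main} does not extend to this system.

\end{document}
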